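# Cyclic Steiner systems and optimal optical orthogonal codes of all large orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every block size $k$ and all sufficiently large $v$, we determine when a cyclic Steiner system $S(2,k,v)$ or $S(3,k,v)$ exists. In particular, cyclic Steiner quadruple systems exist for all large $v\equiv2,4\pmod 6$. For $t\ge4$ we solve the same problem whenever $v$ has no prime factor less than $t$. We also determine the exact maximum size of a $(v,k,1)$ optical orthogonal code for every $k$ and all large $v$.

## 1. Introduction

A *Steiner system* $S(t,k,v)$ is a family of $k$-subsets (blocks) of a $v$-set that covers every $t$-subset exactly once. Its order must be *admissible*: $\binom{k-i}{t-i}$ divides $\binom{v-i}{t-i}$ for $0\le i<t$. Each point lies in $r=\binom{v-1}{t-1}/\binom{k-1}{t-1}$ blocks. The system is *cyclic* if its point set is $\mathbb Z_v$ and it is translation invariant. It is *strictly cyclic* if, in addition, every block orbit has length $v$.

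A $(v,k,1)$ *optical orthogonal code* [4] is a family of $k$-subsets of $\mathbb Z_v$ in which no nonzero element occurs twice as a difference within a member. Its maximum size $\Phi(v,k)$ satisfies the Johnson bound $\Phi(v,k)\le\lfloor (v-1)/(k(k-1))\rfloor$.

### Previous results

Keevash [8] proved that Steiner systems exist for all large admissible $v$ (see also [6]), but his theorem gives no symmetry. In the cyclic case the following was known.

- **Pairs.** Cyclic $S(2,k,v)$ were settled for $k=3$ by Peltesohn [13] in 1939, and for $k=4$ by Zhang, Feng and Wang [17] in 2022. For general $k$, Wilson [15] treated large primes $v\equiv1\pmod{k(k-1)}$. Other constructions also need orders of a special form.
- **Triples.** Liu and Feng [10] recently constructed cyclic $S(3,4,v)$ when $v\equiv2,4,10,20\pmod{24}$ and every odd prime factor of $v$ is $1$ or $5$ modulo $12$. These orders have density zero. They note that the cyclic and strictly cyclic problems are unresolved even within a fixed congruence class.
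- **Codes.** The value of $\Phi(v,k)$ is known for $k=3$ [2, 4] and $k=4$ [18, 11]. Chee [3] recently proved that the Johnson bound is attained up to a factor $1-o(1)$ for every $k$. He also constructed cyclic packings covering almost all $t$-sets.

### New results

Fix $k>t\ge2$. In each theorem, $v$ is sufficiently large in terms of $k$ and $t$.

**Theorem 1.** *Suppose that $t\le3$ or $\gcd(v,(t-1)!)=1$. A cyclic $S(t,k,v)$ exists if and only if*

1. *$v$ is admissible,*
2. *$\gcd(v,t)$ divides $k$, and*
3. *either $\gcd(v,k)<t$ or $k\mid v$.*

*If these conditions hold and $k\mid r$, the system can be taken strictly cyclic.*

For large $v$ this gives the following.

- A cyclic $S(2,k,v)$ exists if and only if $v\equiv1$ or $k\pmod{k(k-1)}$.
- A cyclic $S(3,4,v)$ exists if and only if $v\equiv2,4\pmod6$. A strictly cyclic one exists if and only if $v\equiv2,10\pmod{24}$.
- For every $t$ and every prime $k>t$, a cyclic $S(t,k,v)$ exists whenever $v\equiv k\pmod{k!\,t!}$. To my knowledge, no infinite family was known for any $t\ge4$.

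**Theorem 2.** *Let $G$ be any group whose order $v$ is admissible and coprime to $t!$. If $\gcd(v,k)=1$, or $G$ has a subgroup of order $k$, then some $S(t,k,v)$ on $G$ is invariant under left multiplication.*

**Theorem 3.** *For $k\ge3$,*
$$\Phi(v,k)=\left\lfloor\frac{v-1}{k(k-1)}\right\rfloor,$$
*unless $k$ is odd, $v\equiv2\pmod{k(k-1)}$ and $v\equiv4,6\pmod 8$. In that case $\Phi(v,k)$ is smaller by exactly one.*

We do not compute the threshold for $v$. We also do not treat $t\ge4$ when $v$ has a prime factor less than $t$. For example, cyclic $S(5,6,v)$ are not covered.

### Method

We follow the strategy that Wei, Chen and Zhang [14] used for constant-weight codes in the $\ell_1$-metric. One builds a sparse partial solution that removes every divisibility obstruction, and leaves the rest to a general decomposition theorem.

Such theorems do not respect symmetry. We therefore choose one representative of each orbit of $t$-sets, all inside a small random subset of the group. The representatives form a hypergraph dense enough for Keevash's theorem, and the translates of any decomposition of it give an invariant design. The main work is to show that removing a sparse family of blocks makes this hypergraph divisible.

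The local correction argument in Section 3 is modelled on the heavy-face arguments for cosystolic expansion [5]. Character sums were used to construct designs in [9].

## 2. Tools

Implicit constants depend only on $k$ and $t$, and all $o(1)$ terms are uniform. Put
$$m_i=\binom{k-i}{t-i},\qquad M=k!,\qquad \mathbb T=\mathbb Q/\mathbb Z.$$
We write $S\cup x$ for $S\cup\{x\}$.

A $t$-graph, possibly with integer weights, is *divisible* if the degree of every $i$-set is a multiple of $m_i$, for $0\le i<t$. A *decomposition* of a $t$-graph is a partition of its edges into $k$-cliques $\binom Bt$, where $|B|=k$.

**Theorem A** (Graver and Jurkat [7], Wilson [16]). *On at least $k+t$ vertices, every divisible integer-weighted $t$-graph is an integer combination of $k$-cliques.*

In particular, $M$ times a single edge is such a combination.

**Theorem B** (a special case of Keevash [8, Theorem 1.10]). *There are $\alpha_0>0$ and $h_0$ such that the following holds for large $n$ and $n^{-\alpha_0}<\omega<1$. A divisible $t$-graph $H$ on $n$ vertices has a decomposition if it satisfies both conditions below.*

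*(a) Let $F$ be a $t$-graph without isolated vertices. Let $R\subseteq V(F)$ be such that at most $h_0$ edges of $F$ are not contained in $R$. Then every injection $R\to V(H)$ has at least $\omega n^{|V(F)\setminus R|}$ injective extensions to $V(F)$ that map these edges into $H$.*

*(b) The $k$-cliques of $H$ can be given weights in $[\omega n^{t-k},\omega^{-1}n^{t-k}]$ that sum to $1$ on every edge.*

We use the following consequence. Its proof is the weight-correction argument of [1, 6].

**Lemma 4.** *There are $\alpha>0$ and $h$ with the following property. Let $H$ be a divisible $t$-graph on $n$ vertices, and let $n^{-\alpha}\le p\le1$. Suppose that any $s\le h$ distinct $(t-1)$-sets have $(1+o(1))p^sn$ common neighbours. Then $H$ has a decomposition if $n$ is large.*

*Proof.* Take $h=\max\{h_0,\binom{k+t}t\}$, $\alpha=\alpha_0/(4h)$ and $\omega=n^{-\alpha_0/2}$. Embedding one vertex at a time gives (a). It also shows, for $t\le a\le b\le k+t$, that each $a$-clique lies in $(1+o(1))\kappa_{a,b}$ cliques of order $b$, where
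$$\kappa_{a,b}=p^{\binom bt-\binom at}n^{b-a}/(b-a)!.$$

Give each $k$-clique weight $1/\kappa_{t,k}$. An edge $T$ then has total weight $1-e_T$, with $e_T=o(1)$. For each $(k+t)$-clique $U\supset T$, Theorem A gives weights of size $O(1)$ on the $k$-subsets of $U$ that total $1$ on $T$ and $0$ on all other edges. Average these weights over $U$, multiply by $e_T$, and add the result.

After doing this for all $T$, every edge has weight $1$. The weight of each clique has changed by $o(\kappa_{k,k+t}/\kappa_{t,k+t})=o(1/\kappa_{t,k})$. Hence (b) holds. ∎

We also use Chernoff's bound with bounded dependence. Consider a sum of indicators, each determined by a set of independent variables that meets only $O(1)$ of the other such sets. If the mean is at least $v^{\Omega(1)}$, then the sum is $1+o(1)$ times its mean with probability $1-\exp(-v^{\Omega(1)})$. This follows by splitting the indicators into $O(1)$ independent families.

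## 3. An invariant decomposition theorem

From now on, $G$ is a group of order $v$ that is cyclic or satisfies $\gcd(v,t!)=1$. In either case, each equation $x^j=g$ with $2\le j\le t$ has at most $t$ solutions. Translates and invariance refer to left multiplication.

A *short coset* is a set $\langle g\rangle x$ with $2\le\operatorname{ord}(g)\le t$. Each point lies in $O(1)$ short cosets, and translates of short cosets are short cosets. A set is *free* if it contains no short coset. Let $\mathcal X_j$ be the family of free $j$-sets. For $1\le j\le t$, its members have trivial stabilisers. The orbits of $G$ on $\mathcal X_t$ are called *colours*.

We need two elementary facts.

**(F1)** A $(t-1)$-set lies in at most $t$ translates of any given $t$-set.

**(F2)** If $|U|=O(1)$, then all but $O(1)$ points $x\notin U$ have the following properties. No short coset in $U\cup x$ contains $x$. No $t$-subset of $U\cup x$ containing $x$ is a translate of a different $t$-subset of $U\cup x$.

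Only the last assertion needs proof. Suppose that $g(S\cup x)\subseteq U\cup x$, where $S\in\binom U{t-1}$ and $g\ne1$. Then $gx\in U$, so it suffices to bound the number of possible $g$. If $gS$ meets $U$, there are $O(1)$ choices. Otherwise $t=2$, $S=\{a\}$ and $ga=x$. Then $g^2a\in U$, which again leaves $O(1)$ choices.

For a function $f$ on $t$-sets and a $k$-set $B$, put
$$\delta f(B)=\sum_{T\in\binom Bt}f(T).$$
A *cocycle* is a function $f:\mathcal X_t\to\mathbb T$ with $\delta f=0$ on $\mathcal X_k$. If $f$ and $\Gamma\subseteq\mathcal X_t$ are invariant, let $f[\Gamma]$ be the sum of $f$ over one representative of each colour of $\Gamma$.

A *difference family* for $\Gamma$ is a family of $k$-sets whose $t$-subsets, counted with multiplicity, consist of exactly one member of each colour of $\Gamma$. Its translates decompose $\Gamma$, and all their orbits have length $v$.

**Theorem 5.** *Let $v$ be large and let $\Gamma\subseteq\mathcal X_t$ be invariant. Suppose that every $(t-1)$-set lies in at most $\log^2v$ members of $\mathcal X_t\setminus\Gamma$. Then $\Gamma$ has a difference family if and only if $f[\Gamma]=0$ for every invariant cocycle $f$.*

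Necessity follows by summing $\delta f$ over the family. For sufficiency, we first show that an invariant function which is almost a cocycle is close to an invariant cocycle.

Call an invariant $\Gamma'\subseteq\mathcal X_t$ *dense in* $Y\subseteq G$ if, for every $(t-1)$-set $S$, at most $|Y|/\log v$ points $x\in Y$ satisfy $S\cup x\in\mathcal X_t\setminus\Gamma'$. Call a set *good for* $\Gamma'$ if it is free and its $t$-subsets lie in $\Gamma'$ and have distinct colours. If $\Gamma'$ is dense in $G$, then adding one point at a time and using (F2) gives:

**(E)** A uniformly random $k$-set containing a given good set is good with probability $1-o(1)$. The same holds with "free" in place of "good".

**Lemma 6.** *Let $\Gamma'$ be dense in $G$, and let $f:\mathcal X_t\to\mathbb T$ be invariant. Suppose that $\delta f(B)\ne0$ for at most $\varepsilon\binom vk$ good $k$-sets $B$. Then some invariant cocycle agrees with $f$ on all but $O(\varepsilon v^{t-1})$ colours of $\Gamma'$.*

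*Proof.* Extend $f$ by zero to all $t$-sets. Let $\mathcal Y$ be either the family of good sets or the family of free sets. Call a $k$-set $B$ *violated* if $B\in\mathcal Y$ and $\delta f(B)\neq0$. Let $b(I)$ be the proportion of $k$-sets containing $I$ that are violated.

**Claim.** *Let $I\in\mathcal Y$ have size $j\in[1,k]$, and suppose that $b(I_0)\le\gamma$ for all $I_0\subsetneq I$. Then there is a function $u$ such that*
$$\delta f(I\cup Z)=\sum_{U\in\binom Z{t-j}}u(U)\tag{1}$$
*for all but a proportion $2^j\gamma+o(1)$ of the sets $Z\in\binom{G\setminus I}{k-j}$. For $j>t$ the right side is zero.*

Write $I=\{a_1,\dots,a_j\}$. Choose $a'_1,\dots,a'_j$ and the points of $Z$ at random, all distinct and outside $I$. For $E\subseteq[j]$, obtain $I_E$ from $I$ by replacing $a_i$ with $a_i'$ for each $i\in E$. Then
$$\sum_E(-1)^{|E|}\delta f(I_E\cup Z)=\sum_{U\in\binom Z{t-j}}\ \sum_E(-1)^{|E|}f(I_E\cup U),$$
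because a $t$-set that misses some pair $\{a_i,a_i'\}$ cancels on the left.

For $E\ne\emptyset$, the set $I_E\cup Z$ is within total variation distance $o(1)$ of a uniform $k$-set containing $I\cap I_E$. By (E), $\delta f(I_E\cup Z)=0$ except with probability at most $\gamma+o(1)$. By averaging, fix the $a'_i$ so that all these terms vanish for all but a proportion $2^j\gamma+o(1)$ of the sets $Z$. Let $u(U)$ be the inner sum on the right, and put $u(U)=0$ if $U$ contains some $a_i'$. This proves the claim.

Put $\gamma_j=2^{-(k+2)(k+1-j)}$ for $0\le j\le k$, so that $2^j\gamma_{j-1}\le\gamma_j/4$. Call $I$ *heavy* if $b(I)>\gamma_{|I|}$. Heavy sets lie in $\mathcal Y$, and violated sets are heavy. By the claim, a minimal heavy set cannot have size greater than $t$. Therefore:

$$\text{if a violated set exists, then some minimal heavy set has size at most }t.\tag{2}$$

*Stage 1: correcting the good sets.* Let $\mathcal Y$ be the family of good sets. If $\varepsilon>\gamma_0$, the zero cocycle proves the lemma. Otherwise transitivity gives $b(\{x\})=b(\emptyset)\le\gamma_0$ for every $x$.

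Suppose a violated set exists. Then there is a minimal heavy set $I$ of size $j$ with $2\le j\le t$. Take $u$ from the claim and define the invariant function
$$\hat u(T)=\sum_{g:\ gI\subseteq T}u(g^{-1}T\setminus I).$$
It is nonzero on at most $v^{t-j}$ colours.

A random $k$-set $B\supseteq I$ contains $gI$ for some $g\ne1$ with probability $O(1/v)$. Indeed, $gI\ne I$. The $O(1)$ translates that meet $I$ each contribute $O(1/v)$, and the others each contribute $O(v^{-2})$. When $B$ contains no such translate, $\delta\hat u(B)$ is the right side of (1).

Put $P=v\binom{v-j}{k-j}$. Among the $k$-sets containing a translate of $I$, at least $(\gamma_j-o(1))P$ are violated for $f$. At most $(\gamma_j/4+o(1))P$ of them are violated for $f-\hat u$. All other $k$-sets are unaffected.

Replacing $f$ by $f-\hat u$ therefore reduces the number of violated sets by $\Omega(v^{k-j+1})$ and changes at most $v^{t-j}$ colours. Since $b(\emptyset)$ decreases, we may repeat this until no good set is violated. In total, $O(\varepsilon v^{t-1})$ colours change.

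*Stage 2: extending to all free sets.* Now let $\mathcal Y$ be the family of free sets. By (E), $b(I)=o(1)$ for every good $I$. This includes every free set of size less than $t$.

For $T\in\mathcal X_t\setminus\Gamma'$, the claim gives $u_T\in\mathbb T$ such that $\delta f(B)=u_T$ for a proportion $1-o(1)$ of the $k$-sets $B\supset T$. This value is unique, so it depends only on the colour of $T$. Replace $f(T)$ by $f(T)-u_T$ for all these $T$.

In a proportion $1-o(1)$ of the $k$-sets containing $T$, the only member of $\mathcal X_t\setminus\Gamma'$ is $T$ itself. So now $b(I)=o(1)$ for all free $I$ with $|I|\le t$. By (2), $f$ is a cocycle. This stage changed nothing on $\Gamma'$. ∎

## 4. Proof of Theorem 5

Take $\alpha$ and $h$ from Lemma 4, and set
$$\eta=\min\{\alpha/2,\ 1/(4h+4)\},\qquad \mu=v^\eta,\qquad q=(\mu/v)^{1/t}.$$

### Step 1: a small set containing every colour

Put each point of $G$ in $A_0$ independently with probability $q$. Obtain $A$ by deleting the points of all short cosets contained in $A_0$. Then $A$ is free.

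A free set $I$ of size at most $t$ lies in $A$ with probability $(1-O(q))q^{|I|}$. This event depends only on $I$ and the short cosets meeting $I$. By Chernoff's bound with bounded dependence, we can fix $A$ such that:

- $n:=|A|=(1+o(1))qv$;
- every colour has $(1+o(1))\mu$ members inside $A$.

It follows that
$$n^t=(1+o(1))\mu v^{t-1},\qquad n\ge v^{1/2},\qquad \mu\le n^\alpha,\qquad n\mu^{-h}\ge\mu v^{1/4}.\tag{3}$$

### Step 2: random representatives

Independently for each colour $\xi$, choose a uniformly random member $\rho(\xi)$ inside $A$. Let $H$ consist of the representatives of the colours of $\Gamma$.

Fix distinct $(t-1)$-sets $S_1,\dots,S_s\subset A$, with $s\le h$. For all but $O(\log^2v)$ points $x\in A$, the sets $S_i\cup x$ lie in $\Gamma$ and have distinct colours, by (F2). Each such $x$ is a common neighbour in $H$ with probability $(1+o(1))\mu^{-s}$. By (F1), these events have bounded dependence. So, with probability $1-o(1)$,

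$$\text{any }s\le h\text{ distinct }(t-1)\text{-subsets of }A\text{ have }(1+o(1))\mu^{-s}n\text{ common neighbours in }H.\tag{4}$$

### Step 3: a sparse supply of blocks

Let $N=\lceil n^{t-1}\log^2v\rceil$. Choose uniform $k$-sets $B_1,\dots,B_N\subset G$, independently of each other and of $\rho$. Obtain $\Gamma_i$ from $\Gamma$ by deleting all colours that appear in $B_1,\dots,B_{i-1}$.

Call $i$ *accepted* if $B_i$ is good for $\Gamma_i$. In that case, let $J_i\subseteq H$ be the set of representatives of the colours in $B_i$. The sets $J_i$ are pairwise disjoint.

Fix a $(t-1)$-set $S$ and $Y\in\{A,G\}$. Count the points $x\in Y$ for which $S\cup x$ has a colour appearing in $B_i$. This count is $O(1)$ by (F1), and its mean is $O(|Y|v^{1-t})$. By Chernoff's bound and (3), with probability $1-o(1)$ the sum of these counts over $i$ is
$$O\big(|Y|\,\mu\log^2v/n\big)\quad\text{for all }S\text{ and }Y.\tag{5}$$
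Let $\mathcal D$ be the event that every $\Gamma_i$ is dense in both $A$ and $G$. By (5), $\Pr(\mathcal D)=1-o(1)$.

We will make $H$ divisible by deleting some of the $J_i$.

### Step 4: the blocks detect every obstruction

Let $\mathcal C$ be the group of functions $\chi:\binom At\to\mathbb T$ with $\delta\chi=0$ on $\binom Ak$. By Theorem A, $M\chi=0$ for every $\chi\in\mathcal C$. For a $t$-graph $F$ on $A$, write $\chi(F)=\sum_{T\in F}\chi(T)$.

If $\chi(F)=0$ for all $\chi\in\mathcal C$, then $F$ is divisible. To see this, take $\chi(T)=1/m_{|I|}$ when $T\supseteq I$, and $\chi(T)=0$ otherwise.

Let $\mathcal P\le\mathcal C$ consist of the restrictions of invariant cocycles. Its members vanish on $H$ by hypothesis, and on each $J_i$ by definition. Let $w(\chi)$ be the least support size in the coset $\chi+\mathcal P$. Say that $i$ *detects* $\chi$ if $i$ is accepted and $\chi(J_i)\ne0$.

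**Claim.** *Condition on $B_1,\dots,B_{i-1}$ and the representatives of their colours. If $\Gamma_i$ is dense in $A$ and $G$, then the probability $\varepsilon$ that $i$ detects $\chi$ satisfies $w(\chi)=O(\varepsilon n^t)$.*

The representatives of the colours of $\Gamma_i$ are still independent and uniform. For each colour $\xi$, let $f(\xi)$ be a most frequent value of $\chi$ on the members of $\xi$ in $A$. Let $\beta(\xi)$ be the proportion of those members on which $\chi$ takes another value. For a good $k$-set $B$, let $\varepsilon_B$ be the probability of detection given $B_i=B$. Thus $\sum_B\varepsilon_B=\varepsilon\binom vk$.

Conditioning on all representatives but one shows that $\beta(\xi)\le\varepsilon_B$ for every colour $\xi$ in $B$. Summing over $B$ and using (E) gives
$$\sum_{\xi\subseteq\Gamma_i}\beta(\xi)=O(\varepsilon v^{t-1}).$$
If $B$ is good and $\delta f(B)\ne0$, then
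$$\varepsilon_B\ge1-\sum_{\xi\text{ in }B}\beta(\xi)\ge1-m_0\varepsilon_B.$$
Hence there are at most $(m_0+1)\varepsilon\binom vk$ such sets $B$.

Lemma 6 now gives an invariant cocycle $f^*$ that agrees with $f$ on all but $O(\varepsilon v^{t-1})$ colours of $\Gamma_i$. Put $\chi'=\chi-f^*|_A$. Let its support have $w_1$ members in $\Gamma_i$ and $w_2$ members outside $\Gamma_i$. Then
$$w_1=O(\mu\varepsilon v^{t-1})=O(\varepsilon n^t).$$

Suppose that $T\notin\Gamma_i$ and $\chi'(T)\ne0$. By density in $A$, at least half the $k$-subsets of $A$ containing $T$ have all their other $t$-subsets in $\Gamma_i$. Each such $k$-set determines $T$. Since $\delta\chi'=0$, it also contains a member of the support that lies in $\Gamma_i$. Double counting gives $w_2\le2w_1$, which proves the claim.

### Step 5: achieving divisibility

Let $D(\chi)$ be the number of indices that detect $\chi$, and put $\zeta=\cos(\pi/M)<1$. Applying the claim successively for $i=1,\dots,N$ gives
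$$\mathbb E\big[1_{\mathcal D}\,\zeta^{D(\chi)}\big]\le\exp\big(-c\,w(\chi)\log^2v/n\big)\tag{6}$$
for a constant $c>0$.

We next count the elements of $\mathcal C$ by support size. Suppose that $\chi$ has support size $w$, and put $m=\lfloor k^2w/n\rfloor$. By averaging, some $(k-t)$-set $W\subset A$ meets at most $m$ members of the support. The values on $t$-sets meeting $W$ determine $\chi$, through the equations $\delta\chi(T\cup W)=0$. So $m\ge1$ if $\chi\ne0$, and at most $n^k(Mn^t)^m$ functions have a given value of $m$.

Represent each nonzero coset of $\mathcal P$ by a function of least support. Then (6) gives
$$\mathbb E\Big[1_{\mathcal D}\sum_{0\ne\chi\in\mathcal C/\mathcal P}\zeta^{D(\chi)}\Big]\le\sum_{m\ge1}n^k(Mn^t)^m\exp(-cm\log^2v/k^2)=o(1).$$
Fix an outcome in which (4) and (5) hold and $\sum_{\chi\ne0}\zeta^{D(\chi)}<1$.

Let $L$ be a uniformly random set of accepted indices, and put $H_L=H\setminus\bigcup_{i\in L}J_i$. Write $e(x)=e^{2\pi\sqrt{-1}\,x}$. Then
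$$\mathbb E_L\sum_{\chi\in\mathcal C/\mathcal P}e(\chi(H_L))=\sum_{\chi\in\mathcal C/\mathcal P}e(\chi(H))\prod_{i\text{ accepted}}\frac{1+e(-\chi(J_i))}2 .$$
The term $\chi=0$ equals $1$. Every other term has modulus at most $\zeta^{D(\chi)}$. So the expectation is nonzero, and $\sum_\chi e(\chi(H_L))\ne0$ for some $L$. By orthogonality of characters, $\chi(H_L)=0$ for all $\chi$. Thus $H_L$ is divisible.

By (5) with $Y=A$, each $(t-1)$-set has lost $O(\mu\log^2v)=o(n\mu^{-h})$ neighbours. So (4) holds for $H_L$, and Lemma 4 with $p=1/\mu$ decomposes $H_L$. The cliques of this decomposition, together with the $B_i$ for $i\in L$, form a difference family for $\Gamma$. ∎

## 5. Invariant cocycles

We now make the condition in Theorem 5 explicit. For $u:\mathcal X_i\to\mathbb T$ and $a\ge i$, define $u^{(a)}$ on $\mathcal X_a$ by
$$u^{(a)}(X)=\sum_{I\in\binom Xi}u(I).$$
For $i\le j\le a$ we have $(u^{(j)})^{(a)}=\binom{a-i}{j-i}u^{(a)}$.

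**Lemma 7.** *Let $0\le a<b\le k$, and let $f:\mathcal X_a\to\mathbb T$ satisfy $f^{(b)}=0$. Then $f=\sum_{i<a}u_i^{(a)}$ for functions $u_i:\mathcal X_i\to\mathbb T$ with $\binom{b-i}{a-i}u_i=0$.*

*Proof.* We first extend Theorem A. Take a sufficiently large graph of bounded maximum degree, and forbid some of its cliques of size at least two. Let $\mathcal Z$ be the family of vertex sets containing no forbidden clique. The free sets form such a family.

We claim that every integer-weighted $a$-graph $x$ supported on $\mathcal Z$, and divisible for block size $b$, is an integer combination of $b$-cliques from $\mathcal Z$. We use induction on $a$. For $a=0$, any independent $b$-set suffices.

For $a\ge1$, fix an independent set $W$ of large constant size. Let $y\notin W$. The link of $y$ in $\mathcal Z$ is a family of the same kind, on a vertex set containing all but $O(1)$ points of $W$. The link of $y$ in $x$ is divisible for the parameters $(a-1,b-1)$. By induction, we can subtract multiples of cliques through $y$ to make $x$ vanish on all sets containing $y$. This preserves divisibility. Delete $y$ and repeat until only $W$ remains. Theorem A then proves the claim.

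It follows that $f$, viewed as a homomorphism on $\mathbb Z^{\mathcal X_a}$, vanishes on the kernel of the degree map
$$\mathbb Z^{\mathcal X_a}\longrightarrow\bigoplus_{i<a}\Big(\mathbb Z/\tbinom{b-i}{a-i}\mathbb Z\Big)^{\mathcal X_i}.$$
So $f$ defines a character of the image. Extending this character to the whole direct sum gives the $u_i$. ∎

Thus every cocycle has the form
$$f=\sum_{i<t}u_i^{(t)},\qquad m_iu_i=0.\tag{7}$$
Call $f$ *standard* if the $u_i$ can all be chosen invariant. Call an invariant $\Gamma\subseteq\mathcal X_t$ *balanced* if it is divisible and its number of colours is a multiple of $m_0$.

If $f$ is standard and $\Gamma$ is balanced, then $f[\Gamma]=0$. Indeed, the term $i=0$ vanishes by the condition on the number of colours. For $i\ge1$, stabilisers are trivial, so
$$u_i^{(t)}[\Gamma]=\sum_I\deg_\Gamma(I)\,u_i(I)=0,$$
where $I$ runs over orbit representatives of $\mathcal X_i$.

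Every invariant cocycle is a sum of invariant cocycles of prime-power order. If $f$ is *$\ell$-primary*, meaning that its order is a power of the prime $\ell$, we take the $u_i$ in (7) to be $\ell$-primary too.

**Lemma 8.** *Let $\Gamma$ be balanced, and let $f$ be an $\ell$-primary invariant cocycle. Then $f[\Gamma]=0$ in each of these cases:*

- *(a) $\ell\nmid v$;*
- *(b) $\ell>t$;*
- *(c) $\ell=t$ and $t\mid k$;*
- *(d) $\ell=2$, $t=3$ and $k$ is odd.*

*Proof.* (a) By (7) and divisibility, $vf[\Gamma]=\sum_{T\in\Gamma}f(T)=0$, so $f[\Gamma]=0$. In the other cases we show that $f$ is standard.

(b) If $\ell$ divides none of $k,k-1,\dots,k-t+1$, then $f=0$. Otherwise it divides exactly one of them, say $k-j$. Then $u_i=0$ for $i>j$, and $m_0,\dots,m_j$ have the same $\ell$-part. So $f=u^{(t)}$, where
$$u=\sum_{i\le j}\tbinom{t-i}{j-i}^{-1}u_i^{(j)},\qquad m_ju=0.$$
By Lemma 7, the difference of two solutions of $u^{(t)}=f$ on $\mathcal X_j$ is killed by $t!$. Hence the $\ell$-primary solution is unique, and therefore invariant.

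(c) Here $\ell\nmid m_i$ for $i\ge1$, so $f$ is the constant $u_0$.

(d) Here $m_2$ is odd, and $m_0$ and $m_1$ have the same $2$-part. So $f=u^{(3)}$, where $u=u_1+u_0/3$ and $m_1u=0$. By Lemma 7, the difference of two solutions on $\mathcal X_1$ is killed by $3$. As in (b), $u$ is invariant. ∎

**Lemma 9.** *Let $G=\mathbb Z_v$, let $t=3$, and let $k$ be even. The difference of any two nonstandard $2$-primary invariant cocycles is standard.*

*Proof.* Let $f$ be a $2$-primary invariant cocycle. In (7), choose a $2$-primary $u'$ with $2u'=u_1$, and put $u=u_2+(u')^{(2)}$. Since $2m_1=(k-1)(k-2)$ and $k-1$ is odd,
$$f=u^{(3)}+u_0,\qquad (k-2)u=0.$$
The function $d(I)=u(I+1)-u(I)$ satisfies $d^{(3)}=0$. Since $d$ is $2$-primary, Lemma 7 gives $d=s^{(2)}$ for some $s:\mathbb Z_v\to\{0,\tfrac12\}$.

Suppose that $\sum_xs(x)=0$. Then $s(x)=y(x+1)-y(x)$ for some $y:\mathbb Z_v\to\{0,\frac12\}$. The function $u-y^{(2)}$ is invariant and is killed by $k-2$. Also $(y^{(2)})^{(3)}=2y^{(3)}=0$. So $f$ is standard.

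Thus a nonstandard $f$ has $\sum_x s(x)=\frac12$. Subtracting the representations of two such cocycles gives a representation with sum $0$. ∎

## 6. Proof of Theorem 3

Take $t=2$ and $G=\mathbb Z_v$. The colours are the differences $\pm1,\dots,\pm\lfloor(v-1)/2\rfloor$. A code of size $s$ is exactly a difference family for a graph $\Gamma$ with $s\binom k2$ colours. Every such $\Gamma$ is balanced, because it is regular of degree $sk(k-1)$.

Put $J=\lfloor(v-1)/(k(k-1))\rfloor$. For $s\in\{J,J-1\}$, only $O(1)$ colours are omitted, so Theorem 5 applies. If $v$ is odd or $k$ is even, Lemma 8 covers every prime, and $\Phi(v,k)=J$.

Now let $v$ be even and $k$ odd. Define $\pi(\{x,y\})=(x-y)/2\in\mathbb T$. A $k$-set with $a$ odd elements has $a(k-a)$ pairs of odd difference. This number is even, so $\pi$ is an invariant cocycle.

By (7), any invariant cocycle has the form $f(\{x,y\})=u_1(x)+u_1(y)+u_0$. The function $d(x)=u_1(x+1)-u_1(x)$ satisfies $d(x)+d(y)=0$ on every free pair. The graph of free pairs is connected and not bipartite, so $d$ is the constant $0$ or the constant $\frac12$. Hence $f$ or $f-\pi$ is a constant cocycle, which is standard.

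Therefore $\Gamma$ has a difference family if and only if it has an even number of odd colours. If at least one colour is omitted, we can choose the omitted colours to achieve this. No colour is omitted precisely when $s=J$ and $v\equiv2\pmod{k(k-1)}$. In that case there are $\lfloor v/4\rfloor$ odd colours, and this number is odd precisely when $v\equiv4,6\pmod8$. ∎

## 7. Proofs of Theorems 1 and 2

Put $d=\gcd(v,k)$. Let $\theta=2$ if $t=3$, and $\theta=1$ otherwise. Under the hypothesis of Theorem 1, every divisor of $v$ that is less than $t$ divides $\theta$. For admissible $v$, reducing
$$r(k-1)\cdots(k-t+1)=(v-1)\cdots(v-t+1)$$
modulo $d$ gives $d\mid(t-1)!\,(r-1)$. Hence
$$d\mid\theta(r-1).\tag{8}$$

### Necessity

Condition 1 is standard. If $\gcd(v,t)>1$, then $t$ is a prime dividing $v$. The block containing the subgroup of order $t$ is fixed by that subgroup, so $t\mid k$. This is condition 2.

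Suppose that the stabiliser of a block $B$ has order $s\ge t$. Then $B$ is a union of cosets of its stabiliser. If a translation $g$ takes one of these cosets to another, then $|B\cap(B+g)|\ge t$, so $B+g=B$. Thus $B$ is a single coset, and $k\mid v$.

So if $k\nmid v$, every block stabiliser has order $s$ dividing $\theta$. The corresponding orbit contributes $k/s$ to $r$, so $k\mid\theta r$. By (8), $d\mid\theta$, and hence $d<t$. This is condition 3.

### Sufficiency: reduction to a sparse starter

Assume conditions 1–3. Put $\nu=1$ if $k\mid v$, and $\nu=0$ otherwise. Then $k\mid\theta(r-\nu)$. For $\nu=1$ this is (8). For $\nu=0$ it follows from $k\mid vr$ and $d\mid\theta$. Hence
$$r\equiv\nu+\sigma k/2\pmod k,\tag{9}$$
where $\sigma\in\{0,1\}$, and $\sigma=0$ unless $t=3$ and $k$ is even. In that case $v$ is even too, since $k-2$ divides $v-2$.

A *starter* is an invariant family $\mathcal S$ of $k$-sets such that:

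- every $t$-set is covered at most once, and every non-free $t$-set is covered;
- every $(t-1)$-set lies in at most $\log^2v$ covered free $t$-sets;
- the number $r_{\mathcal S}$ of blocks through a point is congruent to $r$ modulo $k$.

The uncovered $t$-sets form a divisible $t$-graph $\Gamma$ with $m_0(r-r_{\mathcal S})/k$ colours. So $\Gamma$ is balanced. By Theorem 5, it suffices to find a starter for which $f[\Gamma]=0$ for all invariant cocycles $f$.

If $k\mid r$, then $\nu=\sigma=0$. The starters below then have only orbits of length $v$, which gives the strictly cyclic assertion.

### The case $\gcd(v,(t-1)!)=1$

Here $\sigma=0$. If $\nu=1$, let $\mathcal S$ consist of the left cosets of a subgroup of order $k$. Otherwise let $\mathcal S$ be empty.

Short cosets exist only if $t$ is a prime dividing $v$. Conditions 2 and 3 then give $t\mid k$ and $k\mid v$, so $\mathcal S$ covers them. Thus $\mathcal S$ is a starter, and Lemma 8(a)–(c) covers every prime.

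The same argument proves Theorem 2. It also completes Theorem 1, except when $t=3$ and $v$ is even.

### The case $t=3$, $v=2z$

Call the pairs $\{x,x+z\}$ *antipodal*. Images and preimages below refer to the map $\mathbb Z_v\to\mathbb Z_z$.

**Short orbits.** If $\nu=1$, take as blocks the cosets of the subgroup $K$ of order $k$. Otherwise put $K=\{0\}$ and take no such blocks. As before, this covers the cosets of the subgroup of order $3$, if there is one.

If $\sigma=1$, greedily choose a $(k/2)$-set $Q\subset\mathbb Z_z$ whose nonzero differences are distinct and avoid the image of $K$. This is a modular Golomb ruler with forbidden differences, as in [14]. Add the $z$ translates of its preimage as blocks.

Any two blocks chosen so far meet in at most two points, and each point lies in $\nu+\sigma k/2$ of them.

Let $\lambda_0$ be the number of these blocks that contain $\{0,z\}$. It equals $\nu+\sigma k/2$ for even $k$, and $0$ for odd $k$. Each of these $\lambda_0$ blocks is invariant under adding $z$. So the points $y$ for which the triple $\{0,z,y\}$ is uncovered form the preimage of a set $Y\subseteq\mathbb Z_z\setminus\{0\}$, with
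$$2|Y|=(k-2)(\lambda-\lambda_0),\qquad\lambda=\frac{v-2}{k-2}.$$
The number $\lambda-\lambda_0$ is even. For odd $k$ this holds because $v$ is even. For even $k$ it follows from $r(k-1)=\lambda(v-1)$ and (9). Thus $k-2$ divides $|Y|$, and $|Y|=z-O(1)$.

**A partition of $Y$.** Call an orbit of triples in $\mathbb Z_z$ *forbidden* if it contains a subset of $Q$, a subset of the image of $K$, or the subgroup of order $3$. There are $O(1)$ forbidden orbits. We claim that $Y$ has a partition into $(k-2)$-sets $P$ such that:

- **(P1)** all the triples in the sets $P\cup\{0\}$ lie in distinct, non-forbidden orbits;
- **(P2)** each nonzero difference occurs $O(\log v)$ times within these sets.

Divide $|Y|$ positions into parts of size $k-2$, and assign the elements of $Y$ to the positions by a uniformly random bijection. A failure of (P1) is witnessed by a *bad event* prescribing the values at the positions of one or two triples. At most six positions are involved.

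Condition on one position receiving one given value, and expose the rest of its part. By (F1) and (F2), a bad event inside that part has probability $O(1/z)$. Each of the $O(z)$ triples from other parts has at least two unexposed entries, so it lies in any specified orbit with probability $O(z^{-2})$. Removing the conditioning, the bad events that prescribe a given value at a given position have total probability $O(z^{-2})$.

It follows that all bad events have total probability $O(1)$. Those sharing a position or a value with a given bad event have total probability $O(1/z)$. The local lemma for random bijections [12] implies that, when the latter total is at most $1/4$, no bad event occurs with probability at least $\prod_E(1-2\Pr E)$. So (P1) has probability $\Omega(1)$.

For (P2), fix $g\ne0$ and put $s=\lceil\log v\rceil$. If $3s$ of the pairs $\{y,y+g\}$ lie within parts, then $s$ disjoint ones do. This has probability at most $\binom zs(2k/z)^s=o(1/v)$. Pairs containing $0$ contribute at most two further occurrences. So (P2) has probability $1-o(1)$, which proves the claim.

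**Completing the starter.** For each part $P$, choose any lift $\tilde P\subset\mathbb Z_v$ with one preimage of each element. Add all translates of $B_P=\{0,z\}\cup\tilde P$.

The triples $\{0,z,y\}$ in the blocks $B_P$ have trivial stabilisers. They represent, once each, the previously uncovered orbits of triples containing an antipodal pair.

Every other triple in a block $B_P$ maps onto a triple in a non-forbidden orbit. It is therefore free and previously uncovered. If two such triples were translates, (P1) would force them to be $\{0,a,b\}$ and $\{z,a,b\}$. The translation would fix their common image, so it would be $0$ or $z$. Neither maps the first triple to the second.

By (P2), each non-antipodal pair lies in $O(\log v)$ blocks. Antipodal pairs lie in no free triple. Each new orbit contributes $k$ to $r_{\mathcal S}$. By (9), we have a starter for every choice of lifts.

Lemma 8(a)–(c) and condition 2 handle all odd primes. If $k$ is odd, Lemma 8(d) finishes the proof.

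**The last parity condition.** Suppose that $k$ is even. Place $\mathbb Z_v$ at the vertices of a regular polygon. For a free triple $T$, let $\tau(T)=\frac12$ if the triangle $T$ contains the centre, and let $\tau(T)=0$ otherwise.

In a free $4$-set, either zero or two triangles contain the centre. Summing over the $4$-subsets of a free set $X$ with $|X|\ge4$ gives
$$(|X|-3)\sum_{T\in\binom X3}\tau(T)=0.$$
Hence $\tau$ sums to zero over the triples of every free set of even size. In particular, $\tau$ is an invariant cocycle.

We compute the sum of $\tau$ over the free triples of $B_P$. The triples inside $\tilde P$ contribute zero, since $k-2$ is even. For $a,b\in\tilde P$, the sum $\tau(\{0,a,b\})+\tau(\{z,a,b\})$ equals $\frac12$ exactly when $a$ and $b$ lie on opposite sides of the diameter through $0$ and $z$. If $s$ points of $\tilde P$ lie on one side, the total is therefore
$$s(k-2-s)/2=s/2\quad\text{in }\mathbb T.$$

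Changing the lift of one element changes $s$ by one. We thus obtain two starters whose uncovered $3$-graphs satisfy $\tau[\Gamma]=0$ and $\tau[\Gamma']=\frac12$.

Since $\Gamma'$ is balanced, $\tau$ is not standard. By Lemma 9, every $2$-primary invariant cocycle is either standard or the sum of $\tau$ and a standard cocycle. All of these vanish on $\Gamma$, so Theorem 5 completes the first starter to a cyclic $S(3,k,v)$. ∎
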